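\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\O{{\mathcal{O}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}

\begin{document}

\title[Non-diffeomorphic surfaces with $p_g=1$]{Rational curves in K3 surfaces and homeomorphic non-diffeomorphic surfaces of general type with $p_g=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $2$-dimensional family of simply-connected minimal surfaces of general type with $p_g=1$, $K^2=9$, and canonical class divisible by $3$. It follows that there are minimal surfaces of general type which are homeomorphic to $3\C\P^2\#10\overline{\C\P^2}$ and are not diffeomorphic to each other. Both $p_g$ and $K^2$ are as small as possible for a pair of simply-connected surfaces distinguished by the divisibility of the canonical class. The surfaces are $\Q$-Gorenstein smoothings obtained from one singular rational curve and one chain of $(-2)$-curves in a K3 surface. The same construction gives, uniformly and without a computer search, simply-connected $p_g=1$ surfaces for every $1\leq K^2\leq 9$.
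\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{s1}

Simply-connected minimal surfaces of general type with $p_g=1$ exist for each $1\leq K^2\leq 9$. The cases $K^2=1,2$ are classical \cite{C80,CD89}. Using the $\Q$-Gorenstein smoothing method of Lee and Park \cite{LP07}, H. Park, J. Park and Shin \cite{PPS13} obtained $K^2=3,4,5,6,8$. Reyes and Urz\'ua \cite{RU21} completed the list, producing many degenerations for each $K^2$ from configurations of rational curves in K3 surfaces.

By Freedman's theorem \cite{F82}, such a surface is homeomorphic to $3\C\P^2\#(19-K^2)\overline{\C\P^2}$. Once existence is settled, the basic question is whether the many constructions give different surfaces. \textit{Does the homeomorphism type determine the deformation type, or at least the differentiable structure?} For $K^2=1$ it does, since Catanese \cite{C80} showed that the moduli space is irreducible.

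For large invariants it does not. Catanese \cite{C86} used the divisibility of the canonical class to separate deformation types of homeomorphic surfaces of general type, and Friedman, Moishezon and Morgan \cite{FMM87} used it to separate differentiable structures (see also \cite{E90}). Those examples are branched covers or complete intersections. There the divisibility comes from the adjunction or ramification formula, and $p_g$ is large. Among smaller invariants, the closest work we know is Murakami's study \cite{Mu} of surfaces with $K^2=9$, $\chi=5$ and $K$ divisible by $3$. To our knowledge, no simply-connected surface of general type with $p_g\leq 1$ was known to have a divisible canonical class, and no two homeomorphic minimal ones had been shown to be non-diffeomorphic.

Here we answer the question in the negative for $p_g=1$.

\begin{theorem} \label{main}
Let $(k,d)$ be one of the pairs $(1,1),(2,1),\ldots,(9,1)$ or $(9,3)$, and let $n=2k+2$. There is a minimal surface of general type $Y$ with the following properties.
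\begin{itemize}
\item[(1)] $Y$ is simply-connected, $p_g(Y)=1$, and $K_Y^2=k$.
\item[(2)] $K_Y$ is $d$ times a primitive class in $H^2(Y,\Z)$.
\item[(3)] The deformation space of $Y$ has dimension $20-2k$.
\item[(4)] $Y$ is a $\Q$-Gorenstein smoothing of a surface which is birational to a K3 surface and has one singular point, of type $\frac{1}{n^2}(1,n-1)$.
\end{itemize}
\end{theorem}

The main case is $(9,3)$. The cases $d=1$ recover the values of $K^2$ in \cite{PPS13,RU21} by a single argument.

\begin{corollary} \label{exotic}
There are two simply-connected minimal surfaces of general type with $p_g=1$ and $K^2=9$ which are homeomorphic but not diffeomorphic. In particular, the moduli space of simply-connected surfaces with these invariants is disconnected.
\end{corollary}

This is optimal for the divisibility invariant: it cannot separate homeomorphic simply-connected surfaces with $p_g=0$, nor with $K^2\leq 8$ (Proposition \ref{optimal}).

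The two surfaces in Corollary \ref{exotic} come from configurations with the same intersection matrix, and from the same singularity $\frac{1}{400}(1,19)$. Both are rational blowdowns \cite{FS97} of $K3\#10\overline{\C\P^2}$ along the chain $[22,2,\ldots,2]$. They differ in the way the lattice of the configuration sits inside the K3 lattice. This bears on the relation between configurations and components of the moduli space raised in \cite{RU21}: the intersection matrix and the singularity together do not determine the component.

The configuration we use extends to all $k$ the case (B3) in the list for $K^2=1$ in \cite[Section 2]{RU21}. We do not look for it in a given elliptic fibration. We prescribe a lattice, and then deform a union of two smooth rational curves, in the manner of the Bogomolov--Mumford argument in \cite{MM83}. The method has two limits. It stops at $K^2=9$, so it does not address the symplectic examples with $K^2=10,11,12$ of \cite{RU22}. It also gives $K_Y$ nef and big, and we do not prove that $K_Y$ is ample (see Remark \ref{ample}).

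In Section \ref{s2} we start from the configuration, prove that the associated singular surface is smoothable, and compute the fundamental group and the divisibility of the canonical class of the smoothing. In Section \ref{s3} we obtain the configuration from lattice data. In Section \ref{s4} we give the lattices, and prove Theorem \ref{main} and Corollary \ref{exotic}.

\subsubsection*{Notation and conventions}

\begin{itemize}
\item We work over $\C$. Deformation spaces are analytic germs.
\item A $(-m)$-curve is a smooth rational curve of self-intersection $-m$. A chain of such curves with self-intersections $-b_1,\ldots,-b_\ell$ is written $[b_1,\ldots,b_\ell]$.
\item A double point of a curve is a singularity $y^2=x^m$ with $m\geq 2$.
\item A root of a lattice is a vector of square $-2$. The saturation of a sublattice $M\subset \Lambda$ is $(M\otimes\Q)\cap\Lambda$.
\item A curve and its cohomology class are denoted by the same letter. For standard facts on K3 surfaces we refer to \cite{Hu16}.
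\end{itemize}

\section{Wahl degenerations from one rational curve} \label{s2}

\begin{definition} \label{conf}
Let $k\geq 1$. A \textit{$k$-configuration} in a K3 surface $S$ consists of
\begin{itemize}
\item an irreducible rational curve $C$ with $C^2=2k$, all of whose singularities are double points, and
\item a chain of $(-2)$-curves $E_1,\ldots,E_{2k}$ with $C\cdot E_1=1$ and $C\cdot E_j=0$ for $j>1$.
\end{itemize}
We write $E=\langle E_1,\ldots,E_{2k}\rangle$ and $M=\Z C+E$ for the corresponding sublattices of $H^2(S,\Z)$.
\end{definition}

The lattice $M$ has signature $(1,2k)$. Hence the deformations of $S$ in which $M$ stays of type $(1,1)$ form a smooth germ $\Def(S,M)$ of dimension $19-2k$.

Fix a $k$-configuration, and let $n=2k+2$. The arithmetic genus of $C$ is $k+1$, so $C$ is resolved by a composition $\pi\colon\tilde X\to S$ of $k+1$ blow-ups at double points, possibly infinitely near. None of them lies on the $E_j$. Over a singularity $y^2=x^m$, the exceptional curves form a chain of $(-2)$-curves (possibly empty) followed by a $(-1)$-curve. Only the $(-1)$-curve meets the proper transform $\tilde C$ of $C$. It does so transversally at two points if $m$ is even, and tangentially at one point if $m$ is odd.

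Let $F_1,\ldots,F_{k+1}$ be the total transforms in $\tilde X$ of the exceptional curves. Omitting $\pi^*$ from the notation, we have
\begin{equation} \label{classes}
K_{\tilde X}=\sum_i F_i,\qquad \tilde C=C-2\sum_i F_i,\qquad \tilde C^2=-(n+2).
\end{equation}
Therefore $W=\tilde C+E_1+\ldots+E_{n-2}$ is the Wahl chain $[n+2,2,\ldots,2]$. Let $\phi\colon\tilde X\to X$ be its contraction. Then $X$ is a projective surface with $\chi(\O_X)=2$ and one singular point $p$, of type $\frac{1}{n^2}(1,n-1)$. The $\Q$-Gorenstein deformation space of this singularity is a smooth curve germ, and its nonzero points are smoothings. The Milnor fiber $B$ is a rational homology ball with $H_2(B,\Z)=0$, and $\pi_1(B)=\Z/n$ is a quotient of the fundamental group $\Z/n^2$ of the link \cite{W81,KSB88,FS97}.

The usual way to smooth $X$ is to prove that $H^2(X,T_X)=0$. The criterion in \cite[Section 2]{RU21} needs a nodal configuration, and we will not know that $C$ is nodal. We count dimensions instead.

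\begin{proposition} \label{smoothing}
The class $K_X$ is nef and $K_X^2=k$. The space $\Def^{QG}(X)$ of $\Q$-Gorenstein deformations of $X$ has pure dimension $20-2k$. A general member $Y$ of any of its components is a nonsingular minimal surface of general type with $K_Y^2=k$ and $\chi(\O_Y)=2$, whose deformation space has dimension $20-2k$.
\end{proposition}

\begin{proof}
Intersecting with the curves of $W$, one checks that
$$\phi^*K_X=\sum_i F_i+\frac{n-1}{n}\,\tilde C+\sum_{j=1}^{n-2}\frac{n-1-j}{n}\,E_j .$$
This divisor is effective. It has degree $0$ on $W$ and on the $\pi$-exceptional $(-2)$-curves. On the $\pi$-exceptional $(-1)$-curves, and on each $F_i$, it has degree $-1+\frac{2(n-1)}{n}=\frac{k}{k+1}$. So $K_X$ is nef, and $K_X^2=\phi^*K_X\cdot\sum_iF_i=k$.

The germ $\Def^{QG}(X)$ is cut out in its tangent space $\mathbb T^1$ by at most $\dim\mathbb T^2$ equations, where $\mathbb T^2$ is the obstruction space \cite[Section 3]{H12}. For a projective surface with only Wahl singularities and big canonical class, $\dim\mathbb T^1-\dim\mathbb T^2=10\chi-2K^2$ \cite[Section 4]{RU22}. Thus each component of $\Def^{QG}(X)$ has dimension at least $20-2k$.

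Let $Z\subset\Def^{QG}(X)$ be the reduced zero locus of the smoothing parameter of $p$. We claim that
\begin{equation} \label{equising}
\dim Z\leq 19-2k.
\end{equation}
Over $Z$ the family is locally trivial, so the minimal resolutions form a deformation $(\tilde X_z,W_z)$ of $(\tilde X,W)$. Since $(-1)$-curves are stable under deformation, this family blows down to a deformation $S_z$ of $S$. The images of the curves of $W_z$ have the classes $C,E_1,\ldots,E_{2k}$, and so we get a map $Z\to\Def(S,M)$. Let $Z_0$ be its reduced fiber over the origin.

Over $Z_0$ the family $S_z$ is trivial. The images of the curves of $W_z$ are rational curves in the fixed surface $S$. They do not move, since $S$ is not uniruled. By \eqref{classes}, the $k+1$ centers of the blow-ups $\tilde X_z\to S$ are precisely the double points of $C$, including the infinitely near ones, so they do not move either. Hence the deformation of $X$ over $Z_0$ is trivial. The Kodaira--Spencer map of $\Def^{QG}(X)$ is injective, and so $Z_0$ is a point. This proves \eqref{equising}.

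Since $Z$ is defined by one equation, it follows that each component of $\Def^{QG}(X)$ has dimension exactly $20-2k$, and that none is contained in $Z$. So $Y$ is nonsingular, and it has the same $K^2$ and $\chi$ as $X$. For $m$ large and divisible, $|mK_X|$ is base point free, and $H^1(X,mK_X)=0$ by Kawamata--Viehweg vanishing. Its sections therefore extend to nearby fibers, and $|mK_Y|$ is base point free. Thus $Y$ is minimal of general type. Its deformation space has dimension at most $20-2k$ by openness of versality, and at least $h^1(T_Y)-h^2(T_Y)=20-2k$.
\end{proof}

From now on $Y$ denotes such a smoothing. Let $X^\circ$ be the complement in $X$ of a small open conical neighborhood of $p$. Then $Y$ is diffeomorphic to $X^\circ\cup B$, and $K_Y$ and $K_{\tilde X}$ have the same restriction to $X^\circ$.

Every $\pi$-exceptional $(-1)$-curve meets $\tilde C$ twice, so none of them kills a loop around $W$ directly. We use a Lefschetz argument instead, in the spirit of Nori \cite{No83}.

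\begin{proposition} \label{pi1}
Assume that $E$ is primitive in $H^2(S,\Z)$, and that $M$ has odd index in its saturation. Then $Y$ is simply-connected, and so $p_g(Y)=1$.
\end{proposition}

\begin{proof}
Let $X^*=X\setminus\{p\}=\tilde X\setminus W$, which retracts onto $X^\circ$. The fundamental group of the link surjects onto $\pi_1(B)$. By van Kampen's theorem, it is enough to prove that $\pi_1(X^*)=1$. We first show that this group is cyclic.

Let $\Gamma\subset X$ be the union of the images of the $\pi$-exceptional curves. It is a connected curve through $p$, and $\phi^{-1}(\Gamma)$ contains $\pi^{-1}(C)$. Let $U$ be a regular neighborhood of $\Gamma$. Since $C$ is irreducible and $C^2>0$, the system $|C|$ is base point free \cite{SD74}. It defines a morphism $f\colon X^*\to\P^{k+1}$ with two-dimensional image.

For a morphism $f$ from a nonsingular irreducible variety to projective space with image of dimension at least two, the preimage of a general hyperplane is irreducible, and its fundamental group surjects onto that of the variety \cite[Theorem 1.1]{FL81}. We may choose the general hyperplane so close to the one defining $C$ that its preimage lies in $U$. Hence $\pi_1(U\setminus\{p\})\to\pi_1(X^*)$ is onto.

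The space $U\setminus\{p\}$ is homotopy equivalent to the union of the link of $p$ and $\Gamma\cap X^\circ$. The fundamental group of the link is cyclic. It is generated by a meridian $\mu$ of $\tilde C$, because $\tilde C$ is an end of $W$. There is one connected component of $\Gamma\cap X^\circ$ for each singularity $y^2=x^m$ of $C$.
\begin{itemize}
\item If $m$ is odd, it is a disk with a chain of spheres attached. It adds no generator.
\item If $m$ is even, it is an annulus with a chain of spheres attached, and both boundary circles are meridians of $\tilde C$. It adds a generator $g$ with the relation $g\mu g^{-1}=\mu^{-1}$.
\end{itemize}
So $\langle\mu\rangle$ is a normal subgroup of $\pi_1(X^*)$. The quotient is $\pi_1(X)=\pi_1(\tilde X)=1$. Therefore $\pi_1(X^*)$ is cyclic, and it equals $H_1(X^*,\Z)$.

By the exact sequence of the pair $(\tilde X,X^*)$, this last group is the cokernel of the map $H_2(\tilde X,\Z)\to\Z^{2k+1}$ given by intersection with the curves of $W$. It vanishes if these curves are linearly independent modulo every prime $\ell$. Suppose that
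$$x\Big(C-2\sum_iF_i\Big)+\sum_jx_jE_j\equiv0 \pmod{\ell}.$$
If $\ell$ is odd, then intersecting with $F_1$ gives $x\equiv0$, and all $x_j\equiv0$ because $E$ is primitive. If $\ell=2$, then $xC+\sum_jx_jE_j\equiv0$, and all coefficients vanish because $M$ has odd index in its saturation.
\end{proof}

\begin{proposition} \label{div}
Let $k=9$. Then $K_Y$ is divisible by $3$ in $H^2(Y,\Z)$ if and only if $C\in E+3H^2(S,\Z)$.
\end{proposition}

\begin{proof}
As $n=20$ is prime to $3$, the Milnor fiber $B$ has the $\Z/3$-homology of a point. By excision and duality, $H^2(Y,\Z/3)\to H^2(X^\circ,\Z/3)$ is an isomorphism. On the other hand, the kernel of $H^2(\tilde X,\Z/3)\to H^2(X^\circ,\Z/3)$ is spanned by the curves of $W$. Hence $K_Y$ is divisible by $3$ if and only if there are integers $x,x_j$ with
$$\sum_iF_i\equiv x\Big(C-2\sum_iF_i\Big)+\sum_jx_jE_j \pmod 3.$$
We have $H^2(\tilde X,\Z)=H^2(S,\Z)\oplus\bigoplus_i\Z F_i$. So the congruence means that $x\equiv1$ and $C+\sum_jx_jE_j\equiv0$ modulo $3$.
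\end{proof}

\section{Rational configurations from lattices} \label{s3}

For $1\leq k\leq9$, let $N_k$ be the even lattice with a basis of roots $D,E_0,E_1,\ldots,E_{2k}$, where
$$D\cdot E_0=k+2,\qquad E_{j}\cdot E_{j+1}=1\quad(0\leq j<2k),$$
and all other products of distinct basis vectors are zero. We set
$$h=D+E_0,\qquad E=\langle E_1,\ldots,E_{2k}\rangle,\qquad M=\Z h+E .$$
Then $h^2=2k$, $h\cdot E_1=1$, and $h\cdot E_j=0$ for $j>1$. The class $h$ will be the class of $C$.

The lattice $E$ is negative definite of type $A_{2k}$. Let $a$ and $b$ be the orthogonal projections of $D$ and $E_0$ to $E^\perp\subset N_k\otimes\Q$. We have
\begin{equation} \label{ab}
a^2=-2,\qquad b^2=-\frac{2k+2}{2k+1},\qquad a\cdot b=k+2 .
\end{equation}
In particular $N_k$ has signature $(1,2k+1)$. For $\delta\in N_k\otimes\Q$, let $x(\delta)$ and $y(\delta)$ be the coefficients of $D$ and $E_0$ in $\delta$. The projection of $\delta$ to $E^\perp$ is then $x(\delta)a+y(\delta)b$.

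\begin{definition} \label{adm}
An even overlattice $N\supseteq N_k$ of finite index is \textit{admissible} if
\begin{itemize}
\item[(i)] $N$ embeds primitively in the K3 lattice,
\item[(ii)] every $\delta\in N$ with $x(\delta)y(\delta)=0$ belongs to $N_k$, and
\item[(iii)] every $\delta\in N$ with $x(\delta)y(\delta)<0$ has $\delta^2<-2$.
\end{itemize}
\end{definition}

An overlattice may have new roots, and these could break the basis vectors into several curves. Conditions (ii) and (iii) prevent this.

\begin{proposition} \label{special}
Let $N$ be admissible. There is a K3 surface $S_0$ with $\Pic(S_0)=N$ in which $D,E_0,\ldots,E_{2k}$ are classes of $(-2)$-curves.
\end{proposition}

\begin{proof}
By (i) and the surjectivity of the period map, there is a projective K3 surface $S_0$ with Picard lattice $N$. Let $\eta=a+b$. By \eqref{ab} we have $\eta\cdot a>0$ and $\eta\cdot b>0$, and so $\eta^2>0$. Let $\rho\in E\otimes\Q$ be the vector with $\rho\cdot E_j=1$ for $1\leq j\leq 2k$.

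We claim that the only roots orthogonal to $\eta$ are those of $E$. Indeed, a root $\delta$ has $x(\delta)y(\delta)\geq0$ by (iii). So $\delta\cdot\eta=0$ forces $x(\delta)=y(\delta)=0$, and then $\delta\in E$ by (ii). No root of $E$ is orthogonal to $\rho$, and the walls of the roots are locally finite in the positive cone. Hence all the classes $\eta+\varepsilon\rho$ with $0<\varepsilon\ll1$ lie in one Weyl chamber. After changing the identification $\Pic(S_0)=N$ by a sign and an element of the Weyl group, this chamber is the ample cone.

Now $\eta$ is nef. An irreducible curve $\delta$ has $\delta^2\geq-2$ and $\delta\cdot\eta\geq0$, so by (iii)
$$x(\delta)\geq0\quad\text{and}\quad y(\delta)\geq0 .$$
Each of $D,E_0,\ldots,E_{2k}$ has positive degree on $\eta+\varepsilon\rho$, so it is effective by Riemann--Roch. We look at the components of an effective divisor in each of these classes.

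Let $j\geq1$. The components of $E_j$ have $x=y=0$, so they are positive roots of $E$. A simple root is not a sum of two or more positive roots, and so $E_j$ is irreducible.

Let $R$ be $D$ or $E_0$. One of the coordinates $x,y$ vanishes on all components of $R$. By (ii) the other one is a nonnegative integer on each component, and these integers, counted with multiplicities, add up to $1$. Thus $R=\delta+e$, where $\delta$ is irreducible and $e$ is a nonnegative combination of $E_1,\ldots,E_{2k}$. We get
$$-2\leq\delta^2=-2-2R\cdot e+e^2\leq-2+e^2 .$$
So $e=0$, and $R$ is irreducible.
\end{proof}

The curves $D$ and $E_0$ may be tangent. What matters is that $D+E_0$ has only double points, because this property is open.

\begin{proposition} \label{deform}
Let $N$ be admissible. There is a small deformation $S$ of $S_0$ with a $k$-configuration whose curves have the classes $h,E_1,\ldots,E_{2k}$ under the identification $H^2(S,\Z)=H^2(S_0,\Z)$.
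\end{proposition}

\begin{proof}
Let $T=\Def(S_0,M)$, which is smooth of dimension $19-2k\geq1$, and let $S_t$ be the fiber over $t\in T$. The line bundles with classes in $M$ extend over $T$. For a connected reduced curve $G\subset S_0$ we have $H^i(S_0,\O(G))=0$ for $i>0$, so the sections of $\O(G)$ extend whenever the line bundle does. Hence $E_1,\ldots,E_{2k}$ deform to a chain of $(-2)$-curves in every $S_t$, and the linear systems $|h|$ form a $\P^{k+1}$-bundle over $T$. Let $P$ be the germ of this bundle at the curve $D+E_0$.

Let $r_1,\ldots,r_s$ be the intersection multiplicities of $D$ and $E_0$ at their common points, so that $\sum_ir_i=k+2$. Near the $i$-th point, $D+E_0$ is given by $y^2=x^{2r_i}$. By the Morse lemma with parameters and Weierstrass preparation, the universal curve over $P$ is given there by
$$y^2=g_i(x),$$
where $g_i$ is a monic polynomial of degree $2r_i$ whose coefficients are holomorphic functions on $P$. Away from these neighborhoods the curves are smooth. So all the curves in $P$ are reduced and have only double points.

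Let $j_1=r_1-1$, and $j_i=r_i$ for $i>1$. In the affine space of monic polynomials of degree $2r_i$, those divisible by the square of a monic polynomial of degree $j_i$ form an irreducible closed subvariety of codimension $j_i$. Let $V\subset P$ be the locus where every $g_i$ lies in the corresponding subvariety. It contains the point $D+E_0$. Since $\sum_ij_i=k+1$, we have
$$\dim V\geq\dim P-(k+1)=\dim T .$$
The $\delta$-invariants of the singularities of a curve in $V$ add up to at least $k+1$, which is its arithmetic genus. So every irreducible curve in $V$ is rational.

A reducible curve sufficiently close to $D+E_0$ has two components, with classes $D$ and $E_0$, because its components specialize to subcurves of $D+E_0$. Hence the fiber of $V\to T$ over the origin consists of $D+E_0$ and of irreducible rational curves in $S_0$. As $S_0$ is not uniruled, this fiber has dimension zero. Therefore $V\to T$ is a finite map of germs. It is onto, since $T$ is smooth and $\dim V\geq\dim T$.

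Finally, $D\notin M\otimes\Q$, and so $D$ is not of type $(1,1)$ on $S_t$ for general $t\in T$. A curve $C$ of $V$ over such a $t$ is irreducible. It is rational with only double points, and we take $S=S_t$.
\end{proof}

\section{The surfaces, and two smooth structures for $K^2=9$} \label{s4}

Let $N$ be admissible, and let $Y$ be the surface given by Propositions \ref{deform} and \ref{smoothing}. Since $N$ is primitive in $H^2(S,\Z)$, the saturations of $E$ and $M$ can be computed in $N$. In particular, $E$ is primitive by (ii).

To check (i) we use a theorem of Nikulin \cite[Corollary 1.12.3]{N80}: an even lattice $N$ of signature $(1,r-1)$ with $r\leq20$ embeds primitively in the K3 lattice if $N^*/N$ can be generated by fewer than $22-r$ elements.

\subsection{Primitive canonical class, $1\leq K^2\leq9$}

We take $N=N_k$. The group $N_k^*/N_k$ is generated by the dual basis $D^*,E_0^*,\ldots,E_{2k}^*$. Setting $E_{2k+1}^*=0$, the relations are
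\begin{gather*}
E_{j-1}^*=2E_j^*-E_{j+1}^*\quad(1\leq j\leq2k),\\
(k+2)D^*=2E_0^*-E_1^*,\qquad 2D^*=(k+2)E_0^* .
\end{gather*}
So it is generated by $E_{2k}^*$ and $D^*$, and by $E_{2k}^*$ alone when $k$ is odd. For $k\leq8$ we have $22-r\geq4$. For $k=9$ we have $22-r=2$ and the group is cyclic. This gives (i). Condition (ii) is trivial. If $\delta\in N_k\otimes\Q$ has coordinates $x,y$ with $xy<0$, then by \eqref{ab}
\begin{equation} \label{est}
\delta^2\leq(xa+yb)^2\leq-2(k+2)\,|xy| .
\end{equation}
For $\delta\in N_k$ we have $|xy|\geq1$, and (iii) follows.

The vectors $h,E_0,E_1,\ldots,E_{2k}$ form a basis of $N_k$, so $M$ is primitive. By Proposition \ref{pi1}, the surface $Y$ is simply-connected with $p_g=1$.

If $K_Y$ is divisible by a prime $\ell$, then $\ell^2$ divides $k$, so $\ell$ is $2$ or $3$. The signature of $Y$ is $k-16$, which is not divisible by $16$. By Rokhlin's theorem $Y$ is not spin, and so $\ell\neq2$. If $\ell=3$, then $k=9$, and Proposition \ref{div} contradicts the primitivity of $M$. Thus $K_Y$ is primitive. Together with Proposition \ref{smoothing}, this proves Theorem \ref{main} for $d=1$.

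\subsection{Canonical class divisible by $3$, $K^2=9$}

In $N_9$ we consider the vector
$$v=h+\sum_{j=1}^{6}(E_{3j}-E_{3j-1}).$$
Its products with the basis are
$$v\cdot D=v\cdot E_0=9,\qquad v\cdot E_{3j-2}=0,\qquad v\cdot E_{3j-1}=3,\qquad v\cdot E_{3j}=-3$$
for $1\leq j\leq6$. Its square is $v^2=18-6\cdot6=-18$. So $v/3$ has integral products with $N_9$, and $(v/3)^2=-2$. Therefore
$$N=N_9+\Z\,\frac v3$$
is an even overlattice of index $3$. The discriminant group of $N_9$ has order $11^2\cdot19-40=9\cdot251$, and so that of $N$ is $\Z/251$. This gives (i).

We have $x(v/3)=y(v/3)=1/3$. So for $\delta\in N$ the coordinates $x,y$ lie in $\frac13\Z$, they are congruent modulo $\Z$, and they are integers exactly when $\delta\in N_9$. This gives (ii). It also shows that $xy<0$ implies $|xy|\geq2/9$. Then $\delta^2\leq-44/9<-2$ by \eqref{est}, which is (iii). Hence $N$ is admissible.

The saturation of $M$ is $M+\Z\,v/3$, in which $M$ has index $3$. By Proposition \ref{pi1}, the surface $Y$ is simply-connected with $p_g=1$. The definition of $v$ shows that $C=h\in E+3N$. By Proposition \ref{div} we have $K_Y=3L$ for some $L\in H^2(Y,\Z)$, and $L$ is primitive because $L^2=1$. With Proposition \ref{smoothing}, this completes the proof of Theorem \ref{main}.

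\begin{remark} \label{ample}
For very general $t$ in Proposition \ref{deform}, the lattice $M$ has finite index in $\Pic(S)$. Then the only possible curves of degree zero for $K_X$ are the $(-2)$-curves over singularities $y^2=x^m$ of $C$ with $m\geq4$. So $K_X$ and $K_Y$ are ample as soon as $C$ has only nodes and ordinary cusps. We expect that $C$ is nodal, but we have not proved it.
\end{remark}

\subsection{Smooth structures}

\begin{proof}[Proof of Corollary \ref{exotic}]
Let $Y_1$ and $Y_3$ be the surfaces of Theorem \ref{main} for the pairs $(9,1)$ and $(9,3)$. Both are simply-connected with $b^+=3$ and $b^-=10$. Their intersection forms are odd, since $K^2=9$ is odd. By \cite{F82}, both are homeomorphic to $3\C\P^2\#10\overline{\C\P^2}$.

Their signature is nonzero, so a diffeomorphism between them would preserve the orientation. An orientation preserving diffeomorphism between minimal surfaces of general type preserves the canonical class up to sign \cite{FM97}. But $K_{Y_1}$ is primitive and $K_{Y_3}$ is not. So $Y_1$ and $Y_3$ are not diffeomorphic, and in particular they are not deformation equivalent.
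\end{proof}

We end by checking that the invariants cannot be lowered.

\begin{proposition} \label{optimal}
Let two simply-connected minimal surfaces of general type be homeomorphic as oriented manifolds, and assume that their canonical classes have different divisibilities. Then $K^2\geq9$ and $p_g\geq1$.
\end{proposition}

\begin{proof}
The two surfaces have the same $K^2$ and $p_g$. The two divisibilities have the same parity, as $K$ is divisible by $2$ exactly when the intersection form is even. So one of them is at least $3$, and $K^2\geq9$. If $p_g=0$, then $K^2=9$ by the Bogomolov--Miyaoka--Yau inequality. By Yau's theorem \cite{Y77} the surfaces would be ball quotients, and those are not simply-connected.
\end{proof}

\end{document}
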